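\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\title[Irreducibility of Banach principal series of $\GL_n$]{A short proof of the irreducibility criterion for $p$-adic Banach principal series of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

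\begin{document}

\begin{abstract}
Abe and Herzig determined which $p$-adic Banach principal series of $\GL_n(F)$ are topologically irreducible, for $F/\Q_p$ finite and $n\le 3$. We give a short proof of their theorem that needs neither locally analytic representations nor Jacquet modules. The proof works for every $n$. With small changes it also gives the corrected form of Schneider's conjecture for split groups.
\end{abstract}

\maketitle

\section{Introduction}

Fix two finite extensions $F$ and $C$ of $\Q_p$. Let $G=\GL_n(F)$, and let $B\supset T$ be its subgroups of upper-triangular and of diagonal matrices. A continuous character $\chi=\chi_1\otimes\dots\otimes\chi_n\colon T\to C^\times$, viewed as a character of $B$, determines the \emph{Banach principal series} $(\Ind_B^G\chi)^\cts$. Its elements are the continuous functions $f\colon G\to C$ with
\[
f(gb)=\chi(b)^{-1}f(g)\qquad(g\in G,\ b\in B),
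\]
and $G$ acts by $(g'f)(g)=f(g'^{-1}g)$. We are interested in its closed subrepresentations.

As in \cite{AH2}, a character of $F^\times$ is called \emph{non-positive algebraic} if it equals $\prod_\kappa\kappa^{a_\kappa}$ for some integers $a_\kappa\le0$. Here $\kappa$ runs over the $\Q_p$-embeddings of $F$ into an algebraic closure $\overline C$ of $C$.

\begin{thm}\label{thm:main}
For every $n\ge1$ the following are equivalent:
\begin{enumerate}
\item $(\Ind_B^G\chi)^\cts$ is topologically reducible;
\item $\chi_i\chi_{i+1}^{-1}$ is non-positive algebraic for some $1\le i<n$.
\end{enumerate}
\end{thm}

For $n\le3$ this is the main theorem of Abe--Herzig \cite[Theorem 1.1]{AH2}. They asked whether it holds for all $n$, and as far as we know the case $n\ge4$ is new. The case of $\GL_2(\Q_p)$ appears in \cite[Proposition 2.6]{Sch}. For general $n$, sufficient conditions for irreducibility were known in terms of the derivative of $\chi$ \cite{Sch,OS}, its absolute value \cite{BH}, and its reduction \cite{Oll}. Finer conditions, optimal for unitary $\chi$, were obtained in \cite{AH1}.

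The proof in \cite{AH2} rests on \cite{AH1}, where locally analytic vectors and the Orlik--Strauch functors reduce the problem to smooth $\chi$. Bernstein--Zelevinsky theory then leaves one family of characters of the torus of $\GL_3$, which is treated by computing lifts from a Jacquet module on all six Iwahori orbits. We need none of these steps. Apart from textbook facts, our only input is the theorem of Schneider--Teitelbaum \cite{ST} that admissible Banach representations of a compact $p$-adic Lie group form an abelian category.

Here is an outline of the proof that (i) implies (ii). Let $\pi\ne0$ be a closed subrepresentation and $I$ the Iwahori subgroup. We order the orbits $IwB$ lexicographically, and take the last $w\in S_n$ for which the space $\pi_w$ of functions in $\pi$ vanishing on all earlier orbits is non-zero. An element of $\pi_w$ is then determined by its restriction to $IwB$. By admissibility its norm is even controlled by that restriction.

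The space $\pi_w$ is stable under $t=\diag(p^{n-1},\dots,p,1)$. Moreover $IwB/B$ is a product $X\times Y$ of two groups, of which $t$ contracts the first and expands the second. Iterating $t$ gives two facts.
\begin{itemize}
\item Every continuous function on $X\times Y$ that depends only on the first variable extends to an element of $\pi_w$ (Lemma~\ref{lem:exist}).
\item An element of $\pi_w$ that vanishes to high enough order along $X\times\{1\}$ is zero (Lemma~\ref{lem:unique}).
\end{itemize}
If $w$ is the longest element, then $Y$ is trivial and the first fact shows that $\pi$ is the whole space. Otherwise $w(i)<w(i+1)$ for some $i$. We then apply a high finite difference along the corresponding root subgroup to functions provided by the first fact. The result is zero by the second fact, and this says that $\chi_i^{-1}\chi_{i+1}$ is a polynomial.

Some of the ingredients come from earlier work. Lemma~\ref{lem:density} is a simplified variant of the density lemmas of Abe--Herzig \cite[Lemma 2.2, Corollary 2.3]{AH2}. The idea of comparing a sequence in $\pi$ with functions of a special shape and then reducing modulo a uniformizer is theirs. In characteristic $p$, the combination of a contracting torus element with fixed vectors of pro-$p$ groups is familiar from work of Vign\'eras \cite{Vig}, and the action of the contracting monoid on principal series is studied in \cite{Erd}. Lemma~\ref{lem:char}(ii) is a form of Fr\'echet's characterization of polynomials by finite differences. All of these ingredients are proved below in the form we need.

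\subsection{Notation}
The absolute values on $F$ and $C$ are both normalized by $\abs p=p^{-1}$. We write $\cO_F$, $\cO_C$ for the rings of integers and $\varpi_F$, $\varpi_C$ for uniformizers. For a compact space $Z$, the space $C^0(Z,C)$ of continuous functions carries the supremum norm. The characteristic function of a set $A$ is $1_A$. Reducibility is always meant in the topological sense.

Let $U$ and $\overline U$ be the groups of upper- and lower-triangular unipotent matrices. Put $K:=\GL_n(\cO_F)$ and $K_l:=1+p^lM_n(\cO_F)$ for $l\ge1$. Let $I\subset K$ consist of the matrices that are upper-triangular modulo $\varpi_F$. We identify $w\in S_n$ with the matrix sending the $j$-th basis vector to the $w(j)$-th, and we order $S_n$ lexicographically by $(w(1),\dots,w(n))$. The largest element is the longest element $w_0$.

We abbreviate $V:=(\Ind_B^G\chi)^\cts$. This is a Banach space for $\norm f:=\sup_{g\in K}\abs{f(g)}$, and $G$ acts on it by bounded operators.

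\section{Preliminaries}

\subsection{Admissible representations}
Let $H$ be a compact $p$-adic Lie group. A Banach representation of $H$ is admissible if and only if its dual is finitely generated over the noetherian ring $C\otimes_{\cO_C}\cO_C[[H]]$ \cite[Lemma 3.4]{ST}. Thus $C^0(H,C)$ is admissible. So are finite direct sums and, by Hahn--Banach, closed subrepresentations of admissible representations. In particular $V\subset C^0(K,C)$ is an admissible representation of $I$.

By \cite[Theorem 3.5]{ST}, the admissible representations of $H$, with continuous $H$-equivariant linear maps as morphisms, form an abelian category.

\begin{lem}\label{lem:strict}
Let $\theta\colon E_1\to E_2$ be an injective morphism of admissible representations of $H$. Then there is $c>0$ such that $\norm e\le c\norm{\theta(e)}$ for all $e\in E_1$.
\end{lem}
\begin{proof}
Replace $E_2$ by the closure of the image. Then $\theta$ is both a monomorphism and an epimorphism in an abelian category, so it has a continuous inverse.
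\end{proof}

\subsection{A density lemma}
Let $X$ be a pro-$p$ group and $Y$ a non-empty compact space. The group $X$ acts on $C^0(X\times Y,C)$ by left translation in the first variable. We regard $C^0(X,C)$ as the subspace of functions that are independent of the second variable.

\begin{lem}\label{lem:density}
Let $E\subset C^0(X\times Y,C)$ be a closed $X$-stable subspace, and write $d(\psi)$ for the distance from $\psi$ to $E$. Let $\psi_k\in C^0(X,C)$ be functions of norm $1$ with $d(\psi_k)\to0$. Assume that each open subgroup of $X$ contains $\supp(\psi_k)$ for all large $k$. Then $C^0(X,C)\subset E$.
\end{lem}
\begin{proof}
The function $d$ is an $X$-invariant ultrametric seminorm. Let $\delta\le1$ be its supremum on $\Lambda:=C^0(X,\cO_C)$, and suppose that $\delta>0$. Then
\[
M:=\{\psi\in\Lambda\mid d(\psi)\le\abs{\varpi_C}\delta\}
\]
is an $X$-stable $\cO_C$-submodule. It contains $\varpi_C\Lambda$, and it contains $\psi_k$ for large $k$. Let $\overline M$ be its image in $\Lambda/\varpi_C\Lambda$, which is the space of locally constant functions $X\to\cO_C/(\varpi_C)$.

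Let $H\subset X$ be an open subgroup. The functions in $\overline M$ with support in $H$ form a non-zero smooth representation of the pro-$p$ group $H$ in characteristic $p$. Such a representation has a non-zero fixed vector, so $1_H\in\overline M$. As $H$ varies, the translates of the functions $1_H$ span $\Lambda/\varpi_C\Lambda$. Hence $M=\Lambda$, which gives the contradiction $\delta\le\abs{\varpi_C}\delta$. So $\delta=0$ and $\Lambda\subset E$.
\end{proof}

\subsection{The group \texorpdfstring{$\GL_1(F)$}{GL\_1(F)}}
For a continuous character $\eta\colon F^\times\to C^\times$ and $m\ge1$, put
\[
R_{\eta,m}(z):=\sum_{j=0}^m(-1)^j\binom mj\eta(1+jz).
\]
This function is defined at those $z\in F$ for which $1+jz\ne0$ for all $0\le j\le m$.

\begin{lem}\label{lem:char}\leavevmode
\begin{enumerate}
\item We have $\abs{R_{\eta,m}(z)}=O(\abs z^m)$ as $z\to0$.
\item If $R_{\eta,m}$ vanishes identically, then $\eta^{-1}$ is non-positive algebraic.
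\end{enumerate}
\end{lem}
\begin{proof}
(i) Near $1$ we have $\eta=\exp\circ A\circ\log$ for a $\Q_p$-linear map $A\colon F\to C$. Hence $\eta(1+z)=\sum_{d<m}P_d(z)+O(\abs z^m)$, where $P_d$ is a homogeneous polynomial of degree $d$ on the $\Q_p$-vector space $F$. Now use that $\sum_j(-1)^j\binom mj j^d=0$ for $d<m$.

(ii) Taking $z=e/x$ and multiplying by $\eta(x)$, we get $\sum_j(-1)^j\binom mj\eta(x+je)=0$ whenever all the arguments are non-zero. Let $e_1,\dots,e_s$ be a $\Z_p$-basis of $\cO_F$. The function $(a_1,\dots,a_s)\mapsto\eta(a_1e_1+\dots+a_se_s)$ on $\Z_{>0}^s$ has vanishing $m$-th difference in each variable, so it is a polynomial. By density, $\eta$ is a polynomial in the coordinates on all of $\cO_F\setminus\{0\}$.

The embeddings $\kappa$ form a $\overline C$-basis of $\Hom_{\Q_p}(F,\overline C)$. So on the monoid $\cO_F\setminus\{0\}$, the character $\eta$ is a linear combination of characters $\prod_\kappa\kappa^{b_\kappa}$ with all $b_\kappa\ge0$. By linear independence of characters it equals one of them. The equality extends to $F^\times$, which is generated by this monoid.
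\end{proof}

\section{The group \texorpdfstring{$\GL_n(F)$}{GL\_n(F)}}\label{sec:GLn}

Put $\eta_i:=\chi_i^{-1}\chi_{i+1}$. We begin with the well-known implication (ii)$\Rightarrow$(i) of Theorem~\ref{thm:main}. If (ii) holds for $i$, then $\eta_i$ extends to a polynomial function $F\to C$ on the $\Q_p$-vector space $F$. Let $P\supset B$ be the parabolic subgroup whose Levi subgroup $L$ has one block of size $2$, in positions $i,i+1$, and all other blocks of size $1$. For $g\in L$ let $g'$ be the block of size $2$. The function
\[
g\longmapsto\eta_i(g_{ii})\,\chi_{i+1}(\det g')^{-1}\prod_{j\ne i,i+1}\chi_j(g_{jj})^{-1}
\]
lies in the infinite-dimensional space $\sigma:=(\Ind_{B\cap L}^L\chi)^\cts$. It is a polynomial times a character of $L$, so it generates a finite-dimensional subrepresentation $\sigma_0\ne0$. Since $G\to G/P$ has a continuous section, the closed subrepresentation $(\Ind_P^G\sigma_0)^\cts$ of $(\Ind_P^G\sigma)^\cts\cong V$ is non-zero and proper.

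The implication (i)$\Rightarrow$(ii) follows from Lemma~\ref{lem:char}(ii) and the next proposition, whose proof takes up the rest of this section.

\begin{prop}\label{prop:main}
If $V$ has a closed subrepresentation $\pi$ with $0\ne\pi\ne V$, then $R_{\eta_i,m}$ vanishes identically for some $1\le i<n$ and some $m\ge1$.
\end{prop}

\subsection{Iwahori orbits}\label{sec:orbits}
For $w\in S_n$ put $N_w:=w\overline Uw^{-1}$ and $N_{w,0}:=N_w\cap I$. Recall that
\[
G=\coprod_{w\in S_n}IwB,\qquad IwB=N_{w,0}wB.
\]
Let $t:=\diag(p^{n-1},\dots,p,1)$. The map $g\mapsto t^{-1}gt$ multiplies the $(a,b)$-entry by $p^{a-b}$.

\begin{lem}\label{lem:orbit}
Let $g\in N_{w,0}$. Then either $t^{-1}gt\in N_{w,0}$, or $t^{-1}gtw\in IvB$ for some $v<w$. In particular, $t^{-1}IwB\subset\bigcup_{v\le w}IvB$.
\end{lem}
\begin{proof}
A matrix lies in $N_{v,0}v$ if and only if it is integral and satisfies the following condition for every $j$: its $j$-th column has entry $1$ in row $v(j)$, entries in $(\varpi_F)$ below that row, and entry $0$ in the rows $v(1),\dots,v(j-1)$.

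Column reduction brings any element of $G$ into this form, for some $v$, by right multiplication by $B$. Namely, for $j=1,\dots,n$ in turn, let $v(j)$ be the last row in which column $j$ has an entry of maximal absolute value. Divide the column by that entry, and use it to clear row $v(j)$ in the later columns.

The matrix $t^{-1}gtw$ satisfies the above condition on columns with $v=w$. If it is integral, then $t^{-1}gt\in N_{w,0}$. Otherwise let column $j$ be its first non-integral column. The first $j-1$ steps of the reduction change nothing and give $v(1)=w(1),\dots,v(j-1)=w(j-1)$. The non-integral entries of column $j$ lie above row $w(j)$, so $v(j)<w(j)$ and hence $v<w$. The last assertion follows because $t^{-1}gwB=t^{-1}gtwB$.
\end{proof}

Now fix $w\in S_n$, and put $X:=N_{w,0}\cap U$ and $Y:=N_{w,0}\cap\overline U$. These are pro-$p$ groups, and multiplication $X\times Y\to N_{w,0}$ is a homeomorphism (the Iwahori factorization). For $k\ge1$ we have
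\[
X_k:=t^kXt^{-k}\subset X\cap K_k,\qquad t^{-k}Yt^k\subset Y\cap K_k,
\]
and $X_k$ is open in $X$. Define an $X$-equivariant map
\[
r\colon V\to C^0(X\times Y,C),\qquad r(f)(x,y):=f(xyw).
\]
Since $Iw\subset N_{w,0}w(B\cap K)$ and $\abs\chi=1$ on $B\cap K$, we have $\norm{r(f)}=\sup_{g\in I}\abs{f(gw)}$.

Let $\varphi$ be the automorphism $f\mapsto\chi(w^{-1}tw)^{-1}\,tf$ of the Banach space $V$. The scalar is chosen so that
\begin{equation}\label{eq:phi}
(\varphi^kf)(gw)=f(t^{-k}gt^kw)\qquad(f\in V,\ g\in G).
\end{equation}
Let $V_{\ge w}$ be the space of $f\in V$ that vanish on $IvB$ for all $v<w$. It is closed and $I$-stable, and it is $\varphi$-stable by Lemma~\ref{lem:orbit}. For $f\in V_{\ge w}$ we have
\begin{equation}\label{eq:rphi}
r(\varphi^kf)(x,y)=
\begin{cases}
r(f)(t^{-k}xt^k,\,t^{-k}yt^k)&\text{if $x\in X_k$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Indeed, the first case is \eqref{eq:phi}. In the second case $t^{-k}xyt^k\notin N_{w,0}$. Repeated use of Lemma~\ref{lem:orbit} then puts $t^{-k}xyt^kw$ in some $IvB$ with $v<w$, where $f$ vanishes.

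\subsection{Density argument}\label{sec:density}
Let $\pi$ be as in Proposition~\ref{prop:main}. \emph{From now on, $w$ is the largest element of $S_n$ such that $\pi_w:=\pi\cap V_{\ge w}$ is non-zero.} The space $\pi_w$ is closed, and stable under $I$ and $\varphi$.

By the choice of $w$, an element of $\pi_w$ that vanishes on $IwB$ is zero. Thus $f\mapsto(g\mapsto f(gw))$ is an injective morphism $\pi_w\to C^0(I,C)$ of admissible representations of $I$. Lemma~\ref{lem:strict} gives $c>0$ such that
\begin{equation}\label{eq:key}
\norm f\le c\,\norm{r(f)}\qquad(f\in\pi_w).
\end{equation}
In particular, $r$ is injective on $\pi_w$ and $r(\pi_w)$ is closed.

\begin{lem}\label{lem:exist}
We have $C^0(X,C)\subset r(\pi_w)$.
\end{lem}
\begin{proof}
Take $0\ne f\in\pi_w$. After translating by an element of $I$ we may assume that $f(w)\ne0$. After scaling we may assume that $\psi:=r(f)(\cdot,1)\in C^0(X,C)$ has norm $1$. Put $\psi_k(x):=\psi(t^{-k}xt^k)$ for $x\in X_k$, and $\psi_k(x):=0$ for $x\in X\setminus X_k$. Then $\norm{\psi_k}=1$ and $\supp(\psi_k)\subset K_k$. By \eqref{eq:rphi},
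\[
\norm{r(\varphi^kf)-\psi_k}\le\sup_{x\in X,\ y\in Y\cap K_k}\abs{r(f)(x,y)-r(f)(x,1)}.
\]
This tends to $0$ because $r(f)$ is uniformly continuous. Now apply Lemma~\ref{lem:density} with $E=r(\pi_w)$.
\end{proof}

Fix $m\ge1$ such that $p^m$ is larger than the operator norm $\norm{\varphi^{-1}}$ on $V$.

\begin{lem}\label{lem:unique}
Let $h\in\pi_w$. If the supremum of $\abs{r(h)}$ on $X\times(Y\cap K_k)$ is $O(p^{-km})$ as $k\to\infty$, then $h=0$.
\end{lem}
\begin{proof}
By \eqref{eq:rphi} we have $\norm{r(\varphi^kh)}=O(p^{-km})$. Applying \eqref{eq:key} to $\varphi^kh\in\pi_w$ gives
\[
\norm h\le\norm{\varphi^{-1}}^k\,\norm{\varphi^kh}\le c\,\norm{\varphi^{-1}}^k\,\norm{r(\varphi^kh)}\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:proof}
Suppose first that $w=w_0$. Then $Y$ is trivial, so by Lemma~\ref{lem:exist} the space $\pi$ contains every $f\in V$ with support in $Iw_0B$. Finitely many translates of the open and closed set $Iw_0B/B$ cover $G/B$. Hence $\pi=V$, contrary to our assumption.

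So there is an $i$ with $w(i)<w(i+1)$. Put $\eta:=\eta_i$ and $R:=R_{\eta,m}$. We will show that $R$ vanishes identically. Let $\iota\colon\SL_2(F)\to G$ be the embedding in rows and columns $i,i+1$, and set
\[
u:=w\,\iota\begin{pmatrix}1&-1\\0&1\end{pmatrix}w^{-1},\qquad
\bar u(z):=w\,\iota\begin{pmatrix}1&0\\z&1\end{pmatrix}w^{-1}\quad(z\in F).
\]
Since $w(i)<w(i+1)$, we have $u\in U\cap K\subset I$ and $\bar u(z)\in N_w\cap\overline U$.

For $g\in N_w$ let $\zeta(g)$ be the $(i+1,i)$-entry of $w^{-1}gw\in\overline U$. Then $\zeta\colon N_w\to F$ is a homomorphism with $\zeta(\bar u(z))=z$, $\zeta(X)=0$ and $\zeta(N_w\cap K_k)\subset p^k\cO_F$. Its kernel $N'$ is normalized by $u$, because $w^{-1}N'w$ is the unipotent radical of a parabolic subgroup containing the image of $\iota$.

Let $j\in\Z$ and $z\in F$ with $1+jz\ne0$, and put $z_j:=z/(1+jz)$. The identity
\[
\begin{pmatrix}1&j\\0&1\end{pmatrix}\begin{pmatrix}1&0\\z&1\end{pmatrix}
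=\begin{pmatrix}1&0\\z_j&1\end{pmatrix}\begin{pmatrix}1+jz&j\\0&(1+jz)^{-1}\end{pmatrix}
\]
shows that
\begin{equation}\label{eq:u}
(u^jf)\bigl(\nu\,\bar u(z)\,w\bigr)=\eta(1+jz)\,f\bigl(u^{-j}\nu u^j\,\bar u(z_j)\,w\bigr)\qquad(f\in V,\ \nu\in N').
\end{equation}

By Lemma~\ref{lem:exist}, for each $l\ge1$ there is a unique $f_l\in\pi_w$ with $r(f_l)(x,y)=1_{K_l}(x)$.

\begin{lem}\label{lem:fl}\leavevmode
\begin{enumerate}
\item For every $l\ge1$ we have $(1-u)^mf_l=0$.
\item For every $z\in F$ we have $f_l(\bar u(z)w)=1$ for all large $l$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By definition, for $g\in N_{w,0}$ the value $f_l(gw)$ is $1$ if $g\in K_l(\overline U\cap K)$ and is $0$ otherwise. In particular, if $g\in N_{w,0}$ is congruent modulo $K_l$ to some $x'\in U\cap K$, then $f_l(gw)=1_{K_l}(x')$.

Let $x\in X$ and $y\in Y\cap K_l$. Write $xy=\nu\,\bar u(z)$, where $z:=\zeta(y)\in p^l\cO_F$ and $\nu\in N'\cap I$. The elements $y$, $\bar u(z)$ and $\bar u(z_j)$ all lie in $K_l$. Hence $u^{-j}\nu u^j\,\bar u(z_j)$ lies in $N_{w,0}$ and is congruent modulo $K_l$ to $u^{-j}xu^j\in U\cap K$. As $K_l$ is normal in $K$, formula \eqref{eq:u} gives $(u^jf_l)(xyw)=\eta(1+jz)\,1_{K_l}(x)$. So the element $h:=(1-u)^mf_l$ of $\pi_w$ satisfies
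\[
r(h)(x,y)=1_{K_l}(x)\,R(\zeta(y))\qquad(x\in X,\ y\in Y\cap K_l).
\]
By Lemma~\ref{lem:char}(i), the supremum of $\abs{r(h)}$ on $X\times(Y\cap K_k)$ is $O(p^{-km})$. Therefore $h=0$ by Lemma~\ref{lem:unique}.

(ii) Choose $k\ge1$ with $t^{-k}\bar u(z)t^k\in Y$, and let $l$ be so large that $X\cap K_l\subset X_k$. Then $H:=t^{-k}(X\cap K_l)t^k$ is an open subgroup of $X$. Lemma~\ref{lem:exist} provides $f\in\pi_w$ with $r(f)(x,y)=1_H(x)$. By \eqref{eq:rphi} we have $r(\varphi^kf)=r(f_l)$, and so $\varphi^kf=f_l$. Now \eqref{eq:phi} gives
\[
f_l(\bar u(z)w)=f(t^{-k}\bar u(z)t^kw)=1_H(1)=1.\qedhere
\]
\end{proof}

Finally, let $z$ be any point at which $R$ is defined. By Lemma~\ref{lem:fl}(ii) we can choose $l$ such that $f_l(\bar u(z_j)w)=1$ for all $0\le j\le m$. Then \eqref{eq:u} with $\nu=1$ and Lemma~\ref{lem:fl}(i) give
\[
R(z)=\bigl((1-u)^mf_l\bigr)(\bar u(z)w)=0.
\]
This proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}.\qed

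\section{Split groups}

This section is not needed for Theorem~\ref{thm:main}. Let $G$ now be the group of $F$-points of a split connected reductive group. Let $B=TU$ be a Borel subgroup, $T\overline U$ its opposite, and $W$ the Weyl group. The following result implies Schneider's conjecture \cite[Conjecture 2.5]{Sch} in the corrected form proposed in \cite[\S1.2]{AH1}.

\begin{thm}
Let $\chi\colon T\to C^\times$ be a continuous character. If $(\Ind_B^G\chi)^\cts$ is reducible, then $\chi\circ\alpha^\vee$ is non-positive algebraic for some simple root $\alpha$.
\end{thm}
\begin{proof}
Take a split model of $(G,B,T)$ over $\cO_F$. Let $K$ be the group of $\cO_F$-points, $K_l$ the kernel of reduction modulo $p^l$, and $I\subset K$ the Iwahori subgroup attached to $B$. Represent the elements of $W$ in $K$, and write $w_0$ for the longest one. Choose a regular dominant cocharacter $\lambda$ and a regular dominant weight $\mu$. Put $t:=\lambda(p)$ and $d(w):=\langle w\mu,\lambda\rangle$. Order $W$ totally in such a way that $d(v)>d(w)$ implies $v<w$. Then $w_0$ is the largest element.

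We first check Lemma~\ref{lem:orbit} in this setting. Let $M$ be the Weyl module of highest weight $\mu$ over $\cO_F$, and let $\xi$ generate its highest weight space. We grade $M\otimes F$ by $\lambda$ and give it the norm with unit ball $M$. The \emph{leading component} of a non-zero vector is its homogeneous component of lowest degree among those of maximal norm. Modulo $\varpi_F$ the group $I$ acts through the Borel subgroup. Hence for $g\in IvB$ the leading component of $g\xi$ has degree $d(v)$, and after scaling it is congruent to $v\xi$ modulo $\varpi_FM$. This determines $v$, because $\mu$ is regular.

The element $t^{-1}$ multiplies norms in degree $d$ by $p^d$. So it either raises the degree of the leading component or merely rescales that component. Thus if $g\in N_{w,0}$ and $t^{-1}gw\in IvB$, then $v<w$ or $v=w$. In the second case $t^{-1}gt\in N_{w,0}$, since $g'\mapsto g'wB$ is injective on $N_w$. This proves Lemma~\ref{lem:orbit}.

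The remainder of Subsections~\ref{sec:orbits} and~\ref{sec:density}, and the case $w=w_0$ of Subsection~\ref{sec:proof}, apply word for word. If $w\ne w_0$, choose a simple root $\alpha$ with $w\alpha>0$. Let $\iota\colon\SL_2(F)\to G$ be an associated homomorphism defined over $\cO_F$, and put $\eta:=(\chi\circ\alpha^\vee)^{-1}$. Define $u$ and $\bar u(z)$ as before. Let $N'\subset N_w$ be the product of the root subgroups other than that of $-w\alpha$, and define $\zeta\colon N_w\to F$ by $g\in N'\bar u(\zeta(g))$. These objects have all the properties listed in Subsection~\ref{sec:proof}. The argument there shows that $R_{\eta,m}$ vanishes identically, and Lemma~\ref{lem:char}(ii) completes the proof.
\end{proof}

\end{document}
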